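# The correlation polytope has extension complexity $2^n/\mathrm{poly}(n)$, and the square-root conjecture fails in fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the correlation polytope has extension complexity $2^n/n^{O(1)}$. The previous lower bound was $1.5^n$, and $2^n$ is a trivial upper bound. The same argument gives, for every $\delta>0$, explicit $n$-vertex polytopes of fixed dimension $O(\delta^{-2})$ with extension complexity at least $n^{1-\delta}$. This disproves the conjecture of Kwan, Sauermann and Zhao that $O(\sqrt n)$ suffices in every fixed dimension. We also show that linear programs approximating the $m\times m$ positive semidefinite cone to accuracy $\varepsilon$ need size $\varepsilon^{-\Theta(m)}$, for every fixed $m\ge3$. The main proof uses thin slabs, as Afshani and Cheng did for range reporting.

## 1. Introduction

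The *extension complexity* $\operatorname{xc}(Q)$ of a polytope $Q$ is the least number of facets of a polytope that maps affinely onto $Q$. It is at most the number of vertices of $Q$, and it does not increase under affine maps.

### The correlation polytope

Let $\mathrm{COR}(n)=\operatorname{conv}\{xx^{\mathsf T}:x\in\{0,1\}^n\}$. This polytope is affinely isomorphic to the cut polytope of $K_{n+1}$.

Fiorini, Massar, Pokutta, Tiwary and de Wolf [8] proved that $\operatorname{xc}(\mathrm{COR}(n))\ge2^{\Omega(n)}$. Work of Braun and Pokutta [5] gives $1.24^n$, and Kaibel and Weltge [10] proved $1.5^n$. All three bounds use the unique disjointness matrix. To my knowledge $1.5^n$ has remained the best bound; it is the one quoted in the recent paper [13]. We determine the base of the exponential.

**Theorem 1.** For an absolute constant $c>0$,
$$c\,2^n/n^{31}\ \le\ \operatorname{xc}(\mathrm{COR}(n))\ \le\ 2^n .$$

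### Fixed dimension

Let $f(d,n)$ be the largest extension complexity of a polytope with dimension at most $d$ and at most $n$ vertices. For fixed $d\ge2$, the best known lower bound was $\Omega(\sqrt n)$, due to Fiorini, Rothvoß and Tiwary [9] and Padrol [12]. Shitov [14] proved $f(2,n)=O(n^{2/3})$.

Kwan, Sauermann and Zhao [11] proved that random polytopes of fixed dimension have extension complexity $\Theta(\sqrt n)$. They proposed the conjecture, which they called ambitious, that $f(d,n)=O(\sqrt n)$ for every fixed $d$. They also obtained extension complexity $n^{1-o(1)}$, but in dimension $\exp(O(\sqrt{\log n}\log\log n))$.

**Theorem 2.** For each $k\ge2$ there is $c_k>0$ such that, for $d\ge(k+1)(k+4)/2$ and all large $n$,
$$f(d,n)\ \ge\ c_k\,n^{1-15/(k+3)}/\log n .$$

Taking $k=28$ gives $f(464,n)=\Omega(n^{16/31}/\log n)$, so the conjecture is false. In dimension $d$ the exponent is $1-O(d^{-1/2})$. In particular, $f(d(n),n)=n^{1-o(1)}$ whenever $d(n)\to\infty$, however slowly.

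### Approximating the semidefinite cone

Let $D_m$ be the set of real $m\times m$ positive semidefinite matrices of trace at most $1$. Let $\rho_m(\varepsilon)$ be the least extension complexity of a polytope within Hausdorff distance $\varepsilon$ of $D_m$, in the Frobenius norm.

The construction of Ben-Tal and Nemirovski [2] gives $\rho_2(\varepsilon)=O(\log(1/\varepsilon))$. Fawzi [6] showed that the $3\times3$ cone has no exact second-order cone representation. The approximation lower bounds in [4, 7] concern growing $m$. For fixed $m$, I know of no earlier bound that is superlogarithmic in $1/\varepsilon$.

**Theorem 3.** Fix $m\ge3$ and put $\kappa=\max\{1/5,\,(m-14)/6\}$. For all small $\varepsilon$,
$$c_m\,\varepsilon^{-\kappa}/\log(1/\varepsilon)\ \le\ \rho_m(\varepsilon)\ \le\ C_m\,\varepsilon^{-(m-1)/2}.$$

Thus approximations of size polylogarithmic in $1/\varepsilon$ exist exactly when $m\le2$.

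### The method

Afshani and Cheng [1] thicken algebraic hypersurfaces into slabs whose coefficient vectors are *packed* into one tiny box. By polynomial interpolation, two packed slabs cannot overlap substantially unless their coefficients almost coincide. Counting in coefficient space then shows that a data structure can share little memory between queries.

We borrow the thin slabs, and our treatment of the terms of a nonnegative factorization loosely resembles the other steps. Our hypersurfaces are hyperplanes $y=u(x)$. As in [8], squaring turns each one into a valid inequality, with slack $(y-u(x))^2$. A term that serves $u$ must nearly vanish on $y=u(x)$. Together, the terms must still supply mass $s^2$ at each point of the opposite face $y=u(x)+s$ of a thin slab.

Suppose that one term serves two packed hyperplanes. On each vertical line it then has two nearby zeros. By interpolation, a smooth nonnegative function with two such zeros is only of order $s^4$ at distance $s$. So the two hyperplanes must almost coincide wherever the term has mass, and a volume count shows that this is rare.

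The new difficulty is that the terms are arbitrary nonnegative functions, with no smoothness. We handle this with an $L^2$ estimate of large-sieve type. No result of [1] is used as a black box.

## 2. The factorization theorem

Fix integers $k,q\ge2$ and put
$$X=\{0,\dots,q-1\}^k,\qquad N=q^k,\qquad H=k^2q,$$
$$\Omega=[0,H]\times[0,k]^k,\qquad I=[-1,2H+1].$$
For $u=(u_0,\dots,u_k)$ write $u(x)=u_0+\sum_{j=1}^k u_jx_j$. Then $u(x)\in[0,2H]$ for $u\in\Omega$ and $x\in X$. For real $t$, let $u+t$ denote the result of adding $t$ to $u_0$.

**Theorem 4.** There are an absolute positive integer $C_0$ and an absolute $c>0$ with the following property. Let $s=1/(C_0H)$. Suppose that continuous functions $a_i:X\times I\to[0,\infty)$ and $b_i:\Omega\to[0,\infty)$ satisfy
$$(y-u(x))^2\ \le\ \sum_{i=1}^r a_i(x,y)\,b_i(u)\ \le\ (y-u(x))^2+s^4 \tag{1}$$
for all $x,y,u$. Then
$$r\ \ge\ \frac{cN}{H^{12}\log N}.$$

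**Conventions.** In this section $\lesssim$ hides absolute constants. We choose $C_0$ in §2.4; the constants introduced before then do not depend on it. Write $e(t)=e^{2\pi it}$.

Extend each $a_i$ by zero for $y\notin I$, so that the upper bound in (1) holds for all real $y$. Let $\mu$ be the uniform probability measure on $\Omega$. For functions of $u$, the norm $\|\cdot\|$ is that of $L^2(\mu)$. For functions of $(x,y)$, put $\|a\|^2=\sum_x\int a(x,y)^2\,dy$.

In §§2.1–2.3 we study a single term $(a,b)=(a_i,b_i)$.

### 2.1 High frequencies cancel

Fix a real even Schwartz function $\psi$ with $0\le\widehat\psi\le1$ and $\widehat\psi=1$ on $[-1,1]$. Convolving in $y$, put
$$a^{\rm lo}=a*\psi,\qquad a^{\rm hi}=a-a^{\rm lo}.$$
Let $\xi_0(x)=1/q$ and $\xi_j(x)=x_j/q$ for $1\le j\le k$. For $J=(j_1,\dots,j_p)$ let $\xi^J=\xi_{j_1}\cdots\xi_{j_p}$. For $u\in\mathbb R^{k+1}$ define
$$E(u)=\sum_{p=0}^4\frac1{(k+1)^p}\sum_{J\in\{0,\dots,k\}^p}\Big|\sum_{x\in X}\xi^J(x)\,a^{\rm hi}(x,u(x))\Big|.$$

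**Lemma 5.** For every real $t$, we have $\|E(\cdot+t)\|\le9H^{-1/2}\|a\|$.

*Proof.* Fix $J$ and let $f_x=\xi^J(x)\,a^{\rm hi}(x,\cdot)$. Then $\widehat{f_x}$ vanishes on $[-1,1]$, and $\sum_x\int|\widehat{f_x}|^2\le\|a\|^2$. Extend the $u_0$-integral to $\mathbb R$ and apply Plancherel's theorem:
$$\int_\Omega\Big|\sum_x f_x(u(x)+t)\Big|^2d\mu\ \le\ \frac1H\int_{|\tau|\ge1}\ \mathbb E_{v\in[0,k]^k}\Big|\sum_x\widehat{f_x}(\tau)\,e(\tau v\cdot x)\Big|^2d\tau .$$

The vector $\tau v$ is uniform on a cube of side $\ell=k|\tau|\ge k$. Enlarge this cube to side $\lceil\ell\rceil$. The characters indexed by $x\in X$ are orthogonal on the enlarged cube. Since $(\lceil\ell\rceil/\ell)^k\le(1+1/k)^k\le3$, the expectation is at most $3\sum_x|\widehat{f_x}(\tau)|^2$.

The left side is therefore at most $3\|a\|^2/H$. The triangle inequality finishes the proof, as $5\sqrt3<9$. ∎

### 2.2 Interpolation for two packed hyperplanes

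Define the *mass* $M$ and the *cost* $h$ of the term at $u$ by
$$\alpha_u(x)=a(x,u(x)+s),\qquad M(u)=\sum_x\alpha_u(x),$$
$$g(u)=\sum_x a(x,u(x))+s^4\sum_x\int_{\mathbb R}\frac{a(x,u(x)+t)}{(1+|t|)^4}\,dt,$$
$$h(u)=g(u)+E(u-s)+E(u)+E(u+s).$$

Let $\sigma=s/(4kq)$. Since $1/\sigma$ is an integer, $\Omega$ is tiled by cubes of side $\sigma$, which we call *cells*. Let $\theta=k/(k+1)$, so that $\theta^{k+1}\ge1/4$.

**Lemma 6.** Let $u,u'$ lie in the same cell. Put
$$z(x)=\frac{u'(x)-u(x)}s,\qquad u^*=u+\theta(u'-u).$$
Then, for an absolute constant $C_1$,
$$\sum_x z(x)^2\alpha_u(x)\ \le\ C_1k\,\big(h(u)+h(u')+E(u^*)\big).$$

*Proof.* We have $z=\sum_{j=0}^k d_j\xi_j$, where $d_j=q(u'_j-u_j)/s$ satisfies $|d_j|\le1/(4k)\le1/(2(k+1))$. Hence $|z(x)|\le1/2$. Expanding $z^p$ gives
$$\Big|\sum_x z(x)^p\,a^{\rm hi}(x,v(x))\Big|\le E(v)\qquad(0\le p\le4,\ v\in\mathbb R^{k+1}). \tag{2}$$

For a number $z$ with $|z|\le1/2$ and a function $F$ on $[-1,1]$, define
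$$\Lambda_zF=w_+F(1)+w_-F(-1)+w_*F(\theta z)-w_0F(0)-w_1F(z),$$
where
$$w_\pm=\frac{z^2(1\pm z)(1\pm\theta z)}2,\qquad w_*=\frac{1-z^2}{\theta(1-\theta)},$$
$$w_0=\frac{(1-z^2)(1-\theta^2z^2)}\theta,\qquad w_1=\frac{1-\theta^2z^2}{1-\theta}.$$
For $z\ne0$, the value $\Lambda_zF$ is $z^2(1-z^2)(1-\theta^2z^2)$ times the divided difference of $F$ at the five nodes $-1,0,\theta z,z,1$. For $z=0$ it is zero. Thus every smooth $F$ satisfies
$$|\Lambda_zF|\le\max_{[-1,1]}|F^{(4)}|. \tag{3}$$

All five weights are nonnegative. Moreover $w_+\ge z^2/8$ and $w_0,w_1\le k+1$. So every nonnegative $F$ satisfies
$$\tfrac18z^2F(1)\ \le\ (k+1)\big(F(0)+F(z)\big)+\Lambda_zF. \tag{4}$$

Apply (4) to $F_x(t)=a(x,u(x)+st)$ with $z=z(x)$, and sum over $x$. The left side becomes $\frac18\sum_x z(x)^2\alpha_u(x)$. The first term on the right is at most $(k+1)(g(u)+g(u'))$. To bound the last term, split $F_x=F_x^{\rm lo}+F_x^{\rm hi}$ according to $a=a^{\rm lo}+a^{\rm hi}$.

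*Low part.* For $|t|\le1$,
$$\big|(F_x^{\rm lo})^{(4)}(t)\big|=s^4\Big|\int a(x,u(x)+t')\,\psi^{(4)}(st-t')\,dt'\Big|\ \lesssim\ s^4\int\frac{a(x,u(x)+t')}{(1+|t'|)^4}\,dt'.$$
By (3), $\sum_x|\Lambda_{z(x)}F^{\rm lo}_x|\lesssim g(u)$.

*High part.* Each weight is a polynomial in $z$ of degree at most four. Its coefficients are $O(k)$ and do not depend on $x$. The five nodes evaluate $a^{\rm hi}$ on the hyperplanes $u+s$, $u-s$, $u^*$, $u$ and $u'$. By (2),
$$\Big|\sum_x\Lambda_{z(x)}F_x^{\rm hi}\Big|\ \lesssim\ k\big(E(u+s)+E(u-s)+E(u^*)+E(u)+E(u')\big).$$
Adding these estimates proves the lemma. ∎

### 2.3 A volume bound in coefficient space

Put $\gamma=1/(2560\,C_1H^2)$. Call $u\in\Omega$ *good* if $h(u)\le\gamma M(u)$.

**Lemma 7.** Let $\Delta$ be a cell and let $\lambda>0$. Let $\Gamma$ be the set of good $u\in\Delta$ with $\lambda<M(u)\le2\lambda$. Then
$$\int_\Gamma bM\,d\mu\ \le\ 16s^2\mu(\Delta)+6\gamma^{-1}\,\|E\mathbf 1_\Delta\|\,\|b\mathbf 1_\Gamma\|.$$

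*Proof.* Let $\beta=\mu(\Gamma)/\mu(\Delta)$; we may assume $\beta>0$. Let $V$ be the mean of $E^2$ over $\Delta$. Fix $u\in\Gamma$. We bound $\beta$ by splitting the points $u'\in\Gamma$ into two classes.

*Points with $E(u^*)>\gamma\lambda$.* The map $u'\mapsto u^*$ sends $\Delta$ into itself and multiplies volume by $\theta^{k+1}\ge1/4$. By Markov's inequality for $E^2$, these points occupy at most a fraction $4V/(\gamma\lambda)^2$ of $\Delta$.

*The remaining points.* For these, Lemma 6 gives
$$\sum_x z(x)^2\alpha_u(x)\ \le\ C_1k\gamma\,(M(u)+2\lambda+\lambda)\ \le\ 4C_1k\gamma M(u)\ \le\ \frac{M(u)}{640k^2q^2}.$$
Put $\phi(x)=(u'(x)-u(x))/\sigma=4kq\,z(x)$. Then $\sum_x\phi(x)^2\alpha_u(x)\le M(u)/40$. Since $\cos(2\pi\phi)\ge1-20\phi^2$, it follows that
$$\Big|\sum_x\alpha_u(x)\,e(\phi(x))\Big|\ \ge\ M(u)/2.$$
As $u'$ ranges over all of $\Delta$, the vector $(u'-u)/\sigma$ ranges over a unit cube. The integer vectors $(1,x)$ are distinct. By Parseval's identity, the mean square of the last sum over $\Delta$ is
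$$\sum_x\alpha_u(x)^2\le M(u)\max_x\alpha_u(x).$$
So the remaining points occupy at most a fraction $4\max_x\alpha_u(x)/M(u)$ of $\Delta$.

We have shown that, for every $u\in\Gamma$,
$$\beta\ \le\ \frac{4\max_x\alpha_u(x)}{M(u)}+\frac{4V}{(\gamma\lambda)^2}.$$
By (1), $b(u)\alpha_u(x)\le s^2+s^4\le2s^2$. If the first summand is at least $\beta/2$, this gives $b(u)M(u)\le16s^2/\beta$. Otherwise the second summand is at least $\beta/2$, and $M(u)\le2\lambda\le6\gamma^{-1}\sqrt{V/\beta}$. In both cases
$$b(u)M(u)\ \le\ 16s^2/\beta+6\gamma^{-1}\sqrt{V/\beta}\;b(u).$$
Integrate over $\Gamma$, using $\int_\Gamma b\,d\mu\le\sqrt{\beta\mu(\Delta)}\,\|b\mathbf 1_\Gamma\|$ and $V\mu(\Delta)=\|E\mathbf 1_\Delta\|^2$. ∎

### 2.4 Proof of Theorem 4

Choose the absolute integer $C_0$ so large that $3s^2\le\gamma/2$. Restore the index $i$, and let $G_i\subseteq\Omega$ be the set of good points for the $i$th term.

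Discard terms with $b_i\equiv0$, and rescale the others so that $\max b_i=1$. Then (1) gives $a_i\le9H^2$, and so $M_i\le9NH^2$. The interval $(s^2,9NH^2]$ is covered by $T\lesssim\log N$ disjoint intervals of the form $(\lambda,2\lambda]$.

Points with $M_i\le s^2$ contribute at most $s^2$ to $\int b_iM_i\,d\mu$. Sum Lemma 7 over all cells and all $T$ intervals, and apply Cauchy–Schwarz and Lemma 5. This gives
$$\int_{G_i}b_iM_i\,d\mu\ \lesssim\ Ts^2+\gamma^{-1}\sqrt{T/H}\;\|a_i\|\,\|b_i\|. \tag{5}$$
Outside $G_i$ we have $M_i<h_i/\gamma$. By Cauchy–Schwarz and Lemma 5,
$$\int_{\Omega\setminus G_i}b_iM_i\,d\mu\ \le\ \gamma^{-1}\int_\Omega b_ig_i\,d\mu+27\gamma^{-1}H^{-1/2}\|a_i\|\,\|b_i\|. \tag{6}$$

For every $u\in\Omega$, inequality (1) gives $\sum_i b_i(u)M_i(u)\ge Ns^2$. It also gives
$$\sum_i b_i(u)g_i(u)\ \le\ Ns^4\Big(1+\int_{\mathbb R}\frac{t^2+1}{(1+|t|)^4}\,dt\Big)\ \le\ 3Ns^4\ \le\ \frac{\gamma Ns^2}2.$$
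Summing (5) and (6) over $i$ therefore yields
$$Ns^2\ \lesssim\ rTs^2+\gamma^{-1}\sqrt{T/H}\,\sum_i\|a_i\|\,\|b_i\|. \tag{7}$$

Since all terms are nonnegative,
$$\sum_i\|a_i\|^2\|b_i\|^2\ \le\ \sum_x\int_I\int_\Omega\Big(\sum_i a_i(x,y)b_i(u)\Big)^2d\mu\,dy\ \lesssim\ NH^5.$$
Hence $\sum_i\|a_i\|\|b_i\|\lesssim\sqrt{rNH^5}$. Both $s^{-2}$ and $\gamma^{-1}$ are $O(H^2)$, so (7) becomes
$$N\ \lesssim\ rT+H^6\sqrt{rTN}.$$
It follows that $rT\gtrsim N/H^{12}$. ∎

## 3. Proofs of Theorems 1 and 2

The *slack matrix* of a polytope lists the slack of each vertex in each facet inequality. We use Yannakakis's theorem [15]: if $Q$ has positive dimension and $\operatorname{xc}(Q)=r$, then its slack matrix is a product of two nonnegative matrices with inner dimension $r$.

Let $Q^+$ be the cone of nonnegative affine functions on $Q$.

**Lemma 8.** For such $Q$, there are continuous maps $A:Q\to\mathbb R^r_{\ge0}$ and $B:Q^+\to\mathbb R^r_{\ge0}$ with $\ell(p)=\langle A(p),B(\ell)\rangle$ for all $p\in Q$ and $\ell\in Q^+$.

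*Proof.* By Farkas's lemma, the pointed cone $Q^+$ is generated by the facet slack functions. Yannakakis's theorem defines $A$ on the vertices of $Q$ and $B$ on these generators. Triangulate $Q$ and $Q^+$ without adding vertices or rays, and extend both maps piecewise linearly. The identity persists because $\ell(p)$ is affine in $p$ and linear in $\ell$. ∎

With the notation of Section 2, define
$$\Pi(k,q,L)=\operatorname{conv}\{\zeta\zeta^{\mathsf T}:\ \zeta=(1,x,j),\ x\in X,\ j\in\{0,\dots,L\}\}.$$
Let $L_0=(2H+2)/s^2$. This is an integer of size $O(H^3)$.

**Proposition 9.** If $L\ge L_0$, then $\operatorname{xc}(\Pi(k,q,L))\ge cN/(H^{12}\log N)$.

*Proof.* Put $y_j=-1+js^2$, so that $y_0,\dots,y_{L_0}$ subdivide $I$. The expression $y_j-u(x)$ is a linear form in $\zeta=(1,x,j)$. Hence there is a linear functional $\ell_u$, depending continuously on $u$, such that
$$\ell_u(\zeta\zeta^{\mathsf T})=(y_j-u(x))^2.$$
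It is nonnegative on $\Pi=\Pi(k,q,L)$.

Define $p(x,y_j)=\zeta\zeta^{\mathsf T}$, and interpolate linearly in $y$ to obtain $p:X\times I\to\Pi$. For $y\in[y_j,y_{j+1}]$,
$$\ell_u(p(x,y))=(y-u(x))^2+(y-y_j)(y_{j+1}-y).$$
The last summand lies in $[0,s^4]$. So the coordinates of $A(p(x,y))$ and $B(\ell_u)$ from Lemma 8 satisfy (1), and Theorem 4 applies. ∎

**Proof of Theorem 1.** The upper bound is the number of vertices. For the lower bound we may assume that $n$ is large. Take
$$q=2,\qquad k=n-\lceil6\log_2n\rceil-C,\qquad L=2^{n-k}-1.$$
Here $H=2k^2$ and $L_0=O(n^6)$. So $L\ge L_0$ for a suitable absolute integer $C$.

Given $v\in\{0,1\}^n$, let $x$ be its first $k$ bits, and read its remaining bits as a binary integer $j$. Every entry of $\zeta\zeta^{\mathsf T}$ is a polynomial of degree at most two in $v$. Since $v_i=v_i^2$, every such entry is an affine function of $vv^{\mathsf T}$. Thus $\Pi(k,2,L)$ is an affine image of $\mathrm{COR}(n)$. By Proposition 9,
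$$\operatorname{xc}(\mathrm{COR}(n))\ \gtrsim\ 2^k/k^{25}\ \gtrsim\ 2^n/n^{31}.\qquad∎$$

**Proof of Theorem 2.** Fix $k$. The polytope $\Pi(k,q,L_0)$ consists of symmetric $(k+2)\times(k+2)$ matrices with top-left entry $1$. Its dimension is therefore at most
$$\binom{k+3}2-1=\frac{(k+1)(k+4)}2.$$
It has at most $q^k(L_0+1)=O_k(q^{k+3})$ vertices. Choose $q=\Theta_k(n^{1/(k+3)})$ so that this number is at most $n$. By Proposition 9, the extension complexity is
$$\Omega_k\big(q^{k-12}/\log q\big)=\Omega_k\big(n^{1-15/(k+3)}/\log n\big).\qquad∎$$

## 4. Proof of Theorem 3

**Upper bound.** Take a $\delta$-net of the unit sphere in $\mathbb R^m$ with $O_m(\delta^{-(m-1)})$ points. Let $Q$ be the convex hull of $0$ and the matrices $vv^{\mathsf T}$ for $v$ in the net.

The support function of $D_m$ at a symmetric matrix $W$ is $\max\{0,\lambda_{\max}(W)\}$. A net point $v$ within distance $\delta$ of a top unit eigenvector satisfies $v^{\mathsf T}Wv\ge\lambda_{\max}(W)-2\delta^2\|W\|_F$. So $Q$ is within distance $2\delta^2$ of $D_m$. Take $\delta=\sqrt{\varepsilon/2}$.

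**An approximate factorization.** Now let $Q$ be any polytope within distance $\varepsilon$ of $D_m$, and let $r=\operatorname{xc}(Q)$. Let $\ell$ be a linear functional of norm at most $R$ that is nonnegative on $D_m$. Then $\ell+R\varepsilon\in Q^+$.

For $p\in D_m$, let $p'$ be the nearest point of $Q$; it depends continuously on $p$. Lemma 8 gives
$$\ell(p)\ \le\ \langle A(p'),B(\ell+R\varepsilon)\rangle\ \le\ \ell(p)+2R\varepsilon. \tag{8}$$

**The exponent $(m-14)/6$.** We may assume $m\ge15$. Put $k=m-2$ and
$$\zeta=(1,\ x/q,\ y/H),\qquad w=(-u_0,-qu_1,\dots,-qu_k,\ H).$$
Then $|\zeta|^2\le k+10$ and $w\cdot\zeta=y-u(x)$. Apply (8) with
$$p=\frac{\zeta\zeta^{\mathsf T}}{k+10},\qquad \ell(Z)=(k+10)\,w^{\mathsf T}Zw,\qquad R=O_k(q^2).$$
Since $s^4=\Theta_k(q^{-4})$, we can choose $q=\Theta_k(\varepsilon^{-1/6})$ with $2R\varepsilon\le s^4$. Then (1) holds. Theorem 4 gives $r=\Omega_k(q^{m-14}/\log q)$, as required.

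**The exponent $1/5$.** Taking the top-left $3\times3$ block maps $D_m$ onto $D_3$ without increasing distances. So it suffices to treat $m=3$.

For $v,w\in S^2$, apply (8) with $p=vv^{\mathsf T}$, $\ell(Z)=w^{\mathsf T}Zw$ and $R=1$. This gives continuous nonnegative functions with
$$(v\cdot w)^2\ \le\ \sum_{i=1}^r a_i(v)b_i(w)\ \le\ (v\cdot w)^2+2\varepsilon. \tag{9}$$
Discard zero terms and normalize so that $\max a_i=1$. Then $b_i\le1+2\varepsilon\le2$.

Let $\nu_t$ be the rotation-invariant probability measure on pairs $(v,w)$ with $v\cdot w=t$. By the Funk–Hecke formula, the associated averaging operator on $L^2(S^2)$ multiplies spherical harmonics of degree $j$ by the Legendre polynomial $P_j(t)$.

For $|t|\le1/2$ and $j\ge1$, Bernstein's classical inequality gives $|P_j(t)|\lesssim j^{-1/2}$. The identity $(1-t^2)P_j'=j(P_{j-1}-tP_j)$ then gives $|P_j'(t)|\lesssim j^{1/2}$. Hence, for $0\le t\le1/2$,
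$$|P_j(t)-P_j(0)|\ \lesssim\ \min\{j^{-1/2},\,tj^{1/2}\}\ \le\ \sqrt t.$$
The averaging operators at $t$ and at $0$ thus differ by $O(\sqrt t)$ in operator norm. So all Borel sets $U,W\subseteq S^2$ satisfy
$$\nu_t(U\times W)\le\nu_0(U\times W)+O(\sqrt t). \tag{10}$$

Put $t=\sqrt{5r\varepsilon}$. If $t>1/2$, then $r>1/(20\varepsilon)$ and we are done. Otherwise, by (9), every pair with $v\cdot w=t$ satisfies $a_i(v)b_i(w)\ge5\varepsilon$ for some $i$. Round $a_i(v)$ down to a power of two, $\delta$. Then $\varepsilon\le\delta\le1$, and the pair lies in the rectangle
$$\{a_i\ge\delta\}\times\{b_i\ge5\varepsilon/(2\delta)\}.$$

There are $O(r\log(1/\varepsilon))$ such rectangles. On each of them $a_ib_i>2\varepsilon$, so by (9) none contains an orthogonal pair. By (10), each has $\nu_t$-measure $O(\sqrt t)$. Therefore
$$1\ \lesssim\ r\log(1/\varepsilon)\,(r\varepsilon)^{1/4},$$
which gives $r\gtrsim\varepsilon^{-1/5}/\log(1/\varepsilon)$. ∎

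## 5. What remains open

The constants $31$ and $464$ have not been optimized. Theorem 2 does not decide the square-root conjecture in small dimensions. In particular it says nothing about polygons; see [3] for recent work on that case. It also leaves open whether a single fixed dimension admits extension complexity $n^{1-o(1)}$.

## References

1. P. Afshani, P. Cheng. *On semialgebraic range reporting.* SoCG 2022. arXiv:2203.07096.
2. A. Ben-Tal, A. Nemirovski. *On polyhedral approximations of the second-order cone.* Math. Oper. Res. 26 (2001).
3. A. E. Black, C. Hertrich, S. Kober, G. Loho. *Two linear programs are better than one.* arXiv:2610.15909.
4. G. Braun, S. Fiorini, S. Pokutta, D. Steurer. *Approximation limits of linear programs (beyond hierarchies).* Math. Oper. Res. 40 (2015).
5. G. Braun, S. Pokutta. *Common information and unique disjointness.* FOCS 2013.
6. H. Fawzi. *On representing the positive semidefinite cone using the second-order cone.* arXiv:1610.04901.
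7. H. Fawzi. *On polyhedral approximations of the positive semidefinite cone.* arXiv:1811.09649.
8. S. Fiorini, S. Massar, S. Pokutta, H. R. Tiwary, R. de Wolf. *Exponential lower bounds for polytopes in combinatorial optimization.* J. ACM 62 (2015). arXiv:1111.0837.
9. S. Fiorini, T. Rothvoß, H. R. Tiwary. *Extended formulations for polygons.* Discrete Comput. Geom. 48 (2012).
10. V. Kaibel, S. Weltge. *A short proof that the extension complexity of the correlation polytope grows exponentially.* Discrete Comput. Geom. 53 (2015). arXiv:1307.3543.
11. M. Kwan, L. Sauermann, Y. Zhao. *Extension complexity of low-dimensional polytopes.* Trans. Amer. Math. Soc. 375 (2022). arXiv:2006.08836.
12. A. Padrol. *Extension complexity of polytopes with few vertices or facets.* SIAM J. Discrete Math. 30 (2016). arXiv:1602.06894.
13. *Polyhedral methods for cooperative games: small lifts and hard faces.* arXiv:2609.24593.
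14. Y. Shitov. *Sublinear extensions of polygons.* arXiv:1412.0728.
15. M. Yannakakis. *Expressing combinatorial optimization problems by linear programs.* J. Comput. System Sci. 43 (1991).
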